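\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Branch sets of $\Z/2$ harmonic spinors]{The branch set of a $\Z/2$ harmonic spinor is smooth on an open dense subset}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the branch set of a $\Z/2$ harmonic spinor or form, on a smooth Riemannian manifold of any dimension, is a $C^\infty$ submanifold of codimension two near every point at which the frequency is continuous along it. Such points form an open dense subset of the branch set.
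\end{abstract}
\maketitle

\section{Introduction}

De Silva and Savin established in \cite{DS} a boundary Harnack inequality of arbitrary order in slit domains. Its proof is the starting point of this paper, so we begin with the statement.

\begin{thm}[\cite{DS}]
Let $u$ and $U>0$ be harmonic in $B_1\subset\R^{n+1}$ outside a slit contained in $\{x_{n+1}=0\}$. Assume that they are even in $x_{n+1}$ and vanish continuously on the slit. If the edge $\Gamma$ of the slit is $C^{k,\alpha}$, $k\ge1$, then at the points of $\Gamma$ the quotient $u/U$ is $C^{k,\alpha}$ in the variables $x_1,\dots,x_n$ and $\dist(\cdot,\Gamma)$.
\end{thm}

The idea is to compare $u$, in shrinking balls, with polynomial multiples of a singular factor. A factor built from the distance to $\Gamma$ inherits the limited regularity of $\Gamma$ and costs one derivative. The factor $U$ is supplied by the equation and costs nothing. This is what allows one to raise the regularity of a free boundary.

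Here we carry this idea over to two-valued solutions of Dirac equations. The edge is now a closed set $\Sigma$ with no regularity assumed, and there is no positive solution to divide by. We compare the solution with the two-valued functions
$$\re (P\,\zeta^{\kappa}),\qquad \kappa\in\{\tfrac12,\tfrac32,\tfrac52,\dots\},$$
where $P$ and $\zeta$ are complex polynomials which the solution itself selects at each scale. The distance to $\Sigma$ does not appear in these functions, so no regularity of $\Sigma$ is spent. In the limit the sets $\{\zeta=0\}$ give the Taylor expansions of $\Sigma$.

Two further points are needed. First, a Dirac operator with polynomial coefficients maps $P\zeta^\kappa$ to $\zeta^{\kappa-1}$ times a polynomial of bounded degree. The error in the equation is therefore finite dimensional and survives the passage to the limit, and we never have to construct approximate solutions. Second, we estimate all points and all scales at once, in the spirit of Simon's proof of the Schauder estimates by scaling \cite{S2}. This gives the control near $\Sigma$ that barriers provide in \cite{DS}.

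\medskip

{\bf $\Z/2$ harmonic spinors.}
These are solutions $\psi$ of a Dirac equation which are defined only up to sign, and which vanish on the set $\Sigma$ around which the sign changes (see Definition \ref{def}). They describe the limits of divergent sequences of flat $PSL(2,\C)$ connections \cite{T1} and of Seiberg--Witten monopoles with several spinors \cite{HW}. Their deformation theory \cite{Tk,D,P} takes the smoothness of $\Sigma$ as a hypothesis.

Taubes asked in \cite{T} what can be said about this set. In dimensions three and four he proved that $\Sigma$ is the closure of a $C^1$ submanifold of codimension two, and Zhang \cite{Z} proved that it is rectifiable. Very recently Li, Parise and Zhang \cite{LPZ} showed that $\Sigma$ is smooth near the points where the frequency, that is the order of vanishing of $\psi$, equals $\frac12$. Such points need not exist: the harmonic form $d\re z^{\kappa+1}$ has frequency $\kappa$ along its whole branch set. To our knowledge it has remained open whether an arbitrary branch set has any smooth point. We prove that the smooth points are always dense.

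\begin{thm}\label{main}
Let $\psi$ be a $\Z/2$ harmonic spinor on a smooth Riemannian manifold of dimension $n\ge3$, with branch set $\Sigma$. Then a relatively open dense subset of $\Sigma$ is an embedded $C^\infty$ submanifold of codimension two. Near each point of this subset, $|\psi|$ is comparable to $\dist(\cdot,\Sigma)^\kappa$, where $2\kappa$ is an odd integer.
\end{thm}

The theorem holds for every Dirac bundle, and so it includes $\Z/2$ harmonic forms. The whole of $\Sigma$ need not be a manifold, as $d\re (zw)^{3/2}$ on $\C^2$ shows. We make no claim about the measure of the exceptional set.

The closest earlier result for higher frequencies is due to Krummel \cite{K}. He considered two-valued Dirichlet minimizers, $C^{1,\mu}$ harmonic functions and minimal graphs in Euclidean space. He proved that the singular set is analytic near the points at which the frequency is continuous along it. His proof combines the $C^{1,\alpha}$ theory of Krummel and Wickramasekera \cite{KW}, based on Simon's method \cite{S1}, with Legendre-type transformations. The use of continuity points of the frequency comes from \cite{T} and \cite{K}. Our proof is independent of these regularity theorems and of \cite{LPZ}, and it treats all frequencies together. Unlike \cite{K} and \cite{LPZ}, we do not address analyticity.

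Section 2 contains the definitions and the local form of the result, Theorem \ref{local}. In Section 3 we approximate $\psi$ to any order. In Section 4 we deduce that $\Sigma$ is $C^{m,\alpha}$ for every $m$. The auxiliary results used along the way are proved in Section 5.

\section{Notation and main results}

\subsection{Notation}
Let $(M,g)$ be a smooth connected Riemannian manifold of dimension $n\ge3$. Let $E$ be a smooth Dirac bundle, that is, a real Euclidean vector bundle with a metric connection $\nabla$ and a parallel, skew-symmetric Clifford multiplication $\gamma$, with $\gamma(v)^2=-|v|^2$. Its Dirac operator is $D=\gamma(e_a)\nabla_{e_a}$, where $e_a$ is an orthonormal frame and repeated indices are summed. Examples are twisted spinor bundles, and $\Lambda^*T^*M$ with $D=d+d^*$. We write $\N=\{0,1,2,\dots\}$.

The following is the definition of \cite[(1.3), (1.5)]{T}.

\begin{defn}\label{def}
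A \emph{$\Z/2$ harmonic spinor} consists of a closed set $Z\ne M$, a flat Euclidean line bundle $\cI$ over $M\setminus Z$, and a nowhere zero section $\psi$ of $E\otimes\cI$ with $D\psi=0$, such that
\begin{itemize}
\item[(i)] $|\psi|$ extends continuously by $0$ to $Z$;
\item[(ii)] $|\nabla\psi|$, extended by $0$ to $Z$, belongs to $L^2_{loc}(M)$;
\item[(iii)] for each $x\in Z$ there is $\eps>0$ with $\int_{B_r(x)}|\psi|^2=O(r^{n+\eps})$.
\end{itemize}
The \emph{branch set} $\Sigma$ is the closed set of points $x\in Z$ such that $\cI$ is nontrivial on $U\setminus Z$ for every neighborhood $U$ of $x$.
\end{defn}

\begin{lem}\label{basic}
The pair $(\cI,\psi)$ extends to a flat line bundle and a smooth solution on $M\setminus\Sigma$. For each $x\in M$ there is a number $\cN(x)$, called the frequency, such that
$$\int_{B_r(x)}|\psi|^2=r^{n+2\cN(x)+o(1)}\qquad\text{as } r\to0 .$$
The function $\cN$ is upper semicontinuous, and it is positive on $\Sigma$.
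\end{lem}

Near a point $x_0\in\Sigma$ we use normal coordinates with $x_0=0$, and we trivialize $TM$ and $E$ by radial parallel transport. Then $E=\R^k$, the matrices $\gamma_a=\gamma(e_a)$ are constant, and
\begin{equation}\label{D}
D=\gamma_a\,e_a^i(x)\,\p_i+B(x),\qquad e_a^i(0)=\delta_a^i,
\end{equation}
with smooth real coefficients. We set $D_0=\gamma_a\p_a$, so that $D_0^2=-\Delta$. A dot denotes the complex \emph{bilinear} product. For $\omega\in\C^n$ we put $\gamma(\omega)=\omega_a\gamma_a$, and then $\gamma(\omega)^2=-\omega\cdot\omega$. Balls and distances are Euclidean unless we say otherwise.

For $x\in\Sigma$ we define
$$h(x,r)^2=\frac1{|B_r|}\int_{B_r(x)}|\psi|^2,\qquad \psi_{x,r}(X)=\frac{\psi(x+rX)}{h(x,r)},\qquad \Sigma_{x,r}=\frac{\Sigma-x}{r}.$$

A \emph{splitting} is an orthonormal system of linear coordinates $X=(X_1,X_2,y)$ on $\R^n$. Given a splitting we write
$$z=X_1+iX_2,\qquad L=\{z=0\},\qquad \gamma_+=\gamma(dz),\qquad\gamma_-=\gamma(d\bar z).$$
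Thus $D_0=\gamma_+\p_z+\gamma_-\p_{\bar z}+\gamma(dy_l)\p_{y_l}$, and
$$\gamma_\pm^2=0,\qquad \gamma_+\gamma_-+\gamma_-\gamma_+=-4 .$$
If $\kappa\in\frac12+\N$, then $z^\kappa$ is a section of the complexified M\"obius bundle, the nontrivial flat line bundle over $\R^n\setminus L$. A \emph{model} of degree $\kappa$ is a function
$$\varphi=\re(c\,z^\kappa),\qquad c\in\C^k,\qquad\gamma_+c=0,\qquad \int_{B_1}|\varphi|^2=|B_1|,$$
in some splitting. Since $-4c=\gamma_+\gamma_-c$ and $\gamma_+$ is skew, we have $\gamma_-c\ne0$ and $c\cdot c=0$. In particular $|\varphi|=|c||z|^\kappa/\sqrt2$ does not vanish outside $L$.

\subsection{Main results}
Theorem \ref{main} is a consequence of the following local statement.

\begin{thm}\label{local}
Assume that $\cN|_\Sigma$ is continuous at $x_0\in\Sigma$, and let $\kappa=\cN(x_0)$. Then $\kappa\in\frac12+\N$. In a neighborhood of $x_0$ the set $\Sigma$ is a $C^\infty$ submanifold of codimension two, $\cN=\kappa$ on $\Sigma$, and
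\begin{equation}\label{nondeg}
C^{-1}\dist(\cdot,\Sigma)^\kappa\le|\psi|\le C\dist(\cdot,\Sigma)^\kappa .
\end{equation}
\end{thm}

Indeed, by Baire's theorem the upper semicontinuous function $\cN|_\Sigma$ is continuous on a dense subset of $\Sigma$, and by Theorem \ref{local} this subset is open. It also follows that $\cN\ge\frac12$ on all of $\Sigma$. Hence every point of frequency $\frac12$ is a continuity point, and Theorem \ref{local} applies there.

From now on $x_0=0$ and $\kappa$ are as in Theorem \ref{local}. The continuity of the frequency is used only through the next proposition.

\begin{prop}\label{flat}
We have $\kappa\in\frac12+\N$. Let $x_j\in\Sigma$, $x_j\to0$ and $r_j\to0$, and set $\psi_j=\psi_{x_j,r_j}$. Then, along a subsequence, there is a model $\varphi$ of degree $\kappa$ such that
\begin{itemize}
\item[(a)] $\Sigma_{x_j,r_j}\to L$ locally in Hausdorff distance, and $|\psi_j|\to|\varphi|$ in $L^2_{loc}(\R^n)$;
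\item[(b)] on each compact subset of $\R^n\setminus L$ the rescaled line bundles can be identified with the M\"obius bundle for large $j$, and $\psi_j\to\varphi$ smoothly.
\end{itemize}
\end{prop}

Lemma \ref{basic} and Proposition \ref{flat} are proved in Section 5. Constants may depend on $\psi$, on $x_0$ and on the order of approximation.

\section{Approximation of order $m$}

Fix an integer $m\ge1$ and $\alpha\in(0,1)$, and set
$$\beta=m-1+\alpha .$$
In a given splitting we regard polynomials on $\R^n$ as polynomials in $(z,\bar z,y)$. Let $\cP_m$ be the space of pairs $p=(P,G)$, where $P(z,\bar z,y)$ is a $\C^k$-valued polynomial of degree at most $m-1$, and $G(\bar z,y)$ is a complex polynomial of degree at most $m$ which does not involve $z$. We define
$$\Phi_p=\re\big(P\,(z-G)^\kappa\big).$$
Up to sign this is defined on all of $\R^n$. Where $|G|<|z|$ we view it as a section of the M\"obius bundle, by writing $(z-G)^\kappa=z^\kappa(1-G/z)^\kappa$.

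The monomials $z^{i}\bar z^{j}y^\mu$ with $i\in\frac12+\Z$ and $j\in\N$, together with their conjugates, are linearly independent on every ball. Therefore, for a polynomial $Q$,
\begin{equation}\label{indep}
\re(z^{\kappa-1}Q)=0\ \text{ on a ball}\quad\Longrightarrow\quad Q=0 .
\end{equation}
Let $\re(cz^\kappa)$ be a model, and let $K\subset\R^n\setminus L$ be a compact set with nonempty interior. The map $p\mapsto\Phi_p|_K$ is smooth near $(c,0)$, and its differential at that point is
$$T(P,G)=\re\big(z^\kappa P-\kappa\,c\,z^{\kappa-1}G\big).$$
This is injective by \eqref{indep}, because $G$ does not involve $z$. Hence, for $p$ and $p'$ close to $(c,0)$,
\begin{equation}\label{bilip}
C_K^{-1}|p-p'|\le\sup_K|\Phi_p-\Phi_{p'}|\le C_K|p-p'| .
\end{equation}

We work in one of two settings.
\begin{itemize}
\item[(A)] $m=1$, and all models in all splittings are allowed.
\item[(B)] $m\ge2$, and every limit in Proposition \ref{flat} is assumed to be the same model $\varphi_0$, up to sign. Only $\varphi_0$ is allowed, in one fixed splitting.
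\end{itemize}
In Section 4 we use (A) to verify the assumption in (B).

\begin{defn}
We call $\Phi_p$ \emph{admissible} if $|p-(c,0)|\le\sigma$ for an allowed model $\re(cz^\kappa)$, where $p$ is taken in the splitting of that model. The small constant $\sigma$ is fixed in Lemma \ref{par}. The \emph{error} of $\Phi_p$ at $(x,r)$ is
$$\sup\Big\{\min_\pm|\psi_{x,r}(X)\pm\Phi_p(X)|\ :\ X\in B_1,\ \dist(X,\Sigma_{x,r})>\tfrac14\Big\}.$$
The \emph{excess} $\cE(x,r)$ is the infimum of the errors of all admissible functions.
\end{defn}

The goal of this section is the following estimate.

\begin{prop}\label{decay}
In either setting, $\cE(x,r)\le Cr^\beta$ for all $x\in\Sigma$ and $r>0$ with $|x|+r$ sufficiently small.
\end{prop}

We first express the approximations at nearby points and scales in the same coordinates. For $\xi\in L$ and $\rho>0$ let
$$A(\xi,\rho)=\{X\in B_\rho(\xi):\ |z|>\rho/4\}.$$

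\begin{lem}\label{par}
The following holds if $\sigma$ is small. Let $\psi_j\to\varphi=\re(cz^\kappa)$ be as in Proposition \ref{flat}, with $\varphi=\varphi_0$ in setting (B). Let
$$x_j'=x_j+r_j\xi_j\in\Sigma,\qquad r_j'=\rho_jr_j,\qquad\xi_j\to\xi\in L,\qquad\rho_j\to\rho>0 .$$
Then $\cE(x'_j,r'_j)\to0$. Moreover, let $\Phi_j$ be admissible, with errors $\eps_j'\to0$ at $(x'_j,r'_j)$. Then for large $j$ we can write, in the splitting of $\varphi$,
\begin{equation}\label{undo}
\frac{h(x_j',r_j')}{h(x_j,r_j)}\,\Phi_j\Big(\frac{X-\xi_j}{\rho_j}\Big)=\pm\Phi_{p_j}(X),\qquad p_j\in\cP_m,\quad p_j\to(c,0),
\end{equation}
and $\sup_K|\psi_j-\Phi_{p_j}|\le(\rho^\kappa+o(1))\,\eps_j'$ for every compact $K\subset A(\xi,\rho)$.
\end{lem}

\begin{proof}
By Proposition \ref{flat}(a) the quotient in \eqref{undo} tends to $\rho^\kappa$. Thus $\psi_{x'_j,r'_j}$ also converges to $\varphi$, and its branch set converges to $L$. Since $\varphi$ is admissible, the excess tends to $0$.

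The operation in \eqref{undo} preserves the family $\{\Phi_p:p\in\cP_m\}$. It also preserves the convergence of the parameters to $(c,0)$, because $z(\xi_j)\to0$. So it suffices to prove \eqref{undo} when $\xi_j=0$ and $\rho_j=1$. In that case $\Phi_j\to\pm\varphi$ uniformly on a closed ball in $A(0,1)$, and in setting (B) the claim follows from \eqref{bilip}.

In setting (A) we must first change the splitting. A model $\re(c'z'^\kappa)$ is unchanged, up to sign, if we replace $(c',z')$ by $(\pm e^{-i\kappa\theta}c',e^{i\theta}z')$ or by $(\bar c',\bar z')$. Two models which agree up to sign on a ball differ only by such changes: their norms give $|z'|=|z|$, and then \eqref{indep} applies. The set of models is compact. Hence, after such a change, $\Phi_j=\re(b_j\ell_j^\kappa)$, where $\ell_j$ is complex affine and $(b_j,\ell_j)$ is as close to $(c,z)$ as we wish, provided that $\sigma$ is small and $j$ is large. We divide $\ell_j$ by its coefficient $\lambda_j$ of $z$ and multiply $b_j$ by $\lambda_j^\kappa$. This gives $\Phi_j=\Phi_{p_j}$ with $p_j$ close to $(c,0)$, and \eqref{bilip} shows that $p_j\to(c,0)$.

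Finally, $\psi_j$ and $\Phi_{p_j}$ both converge on $K$ to $\varphi$, which does not vanish there. So the minimum in the definition of the error is attained by their difference, and the last estimate follows.
\end{proof}

Next we state a Liouville theorem for a straight branch set. It is proved in Section 5. Let $\cT_m=T(\cP_m)$.

\begin{prop}\label{liouville}
Let $\re(cz^\kappa)$ be a model. Let $V$ be a smooth $\R^k$-valued section of the M\"obius bundle over $\R^n\setminus L$ such that
\begin{equation}\label{lin}
D_0V=\re(z^{\kappa-1}R),\qquad\gamma_+R(0,\bar z,y)=s(\bar z,y)\,c,
\end{equation}
where $R(z,\bar z,y)$ is a $\C^k$-valued polynomial and $s$ is a scalar polynomial. Assume that for all $\xi\in L$ and $\rho>0$ there is $W_{\xi,\rho}\in\cT_m$ with
\begin{equation}\label{camp}
|V-W_{\xi,\rho}|\le2\rho^\kappa\max\{1,\rho^\beta\}\quad\text{in }A(\xi,\rho).
\end{equation}
Then $V\in\cT_m$.
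\end{prop}

The main step is the following improvement of flatness.

\begin{lem}\label{imp}
There is a large constant $\Lambda$ with the following property. Let $x\in\Sigma$, $|x|+\Lambda^2r\le\Lambda^{-1}$ and $\eps\ge r^\beta$. If
\begin{equation}\label{hyp}
\cE(x',r')\le\eps\max\{1,(r'/r)^\beta\}\quad\text{for all }x'\in\Sigma\cap B_{\Lambda r}(x),\ \ \Lambda^{-1}r\le r'\le\Lambda r,
\end{equation}
then $\cE(x,r)\le\eps/2$.
\end{lem}

\begin{proof}
Suppose that the statement fails for $\Lambda=j$ at $(x_j,r_j,\eps_j)$. We pass to a subsequence with $\psi_j\to\varphi=\re(cz^\kappa)$ as in Proposition \ref{flat}. Then
$$\eps_j<2\cE(x_j,r_j)\to0,\qquad r_j^m\le r_j^{1-\alpha}\eps_j=o(\eps_j).$$

\emph{Step 1: local bounds.} Let $\xi\in L$ and $\rho>0$. There are points $\xi_j\in\Sigma_{x_j,r_j}$ with $\xi_j\to\xi$. By \eqref{hyp} and Lemma \ref{par} there are $p_j(\xi,\rho)\to(c,0)$ such that, for each compact $K\subset A(\xi,\rho)$ and all large $j$,
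\begin{equation}\label{near}
\sup_K|\psi_j-\Phi_{p_j(\xi,\rho)}|\le2\eps_j\,\rho^\kappa\max\{1,\rho^\beta\}.
\end{equation}
We set
$$p_j=(P_j,G_j)=p_j(0,1),\qquad V_j=\frac{\psi_j-\Phi_{p_j}}{\eps_j}.$$
The sequence $V_j$ is locally bounded in $A(0,1)$. Suppose that it is bounded on some ball in $A(\xi,\rho)$. Then \eqref{near} and \eqref{bilip} give
\begin{equation}\label{Oeps}
|p_j(\xi,\rho)-p_j|=O(\eps_j),
\end{equation}
and so $V_j$ is locally bounded in all of $A(\xi,\rho)$. These open sets cover the connected set $\R^n\setminus L$. Hence $V_j$ is locally bounded in $\R^n\setminus L$, and \eqref{Oeps} holds for every $(\xi,\rho)$.

\emph{Step 2: the limiting equation.} We have $D_j\psi_j=0$, where
$$D_j=\gamma_ae_a^i(x_j+r_jX)\p_i+r_jB(x_j+r_jX).$$
Replace the coefficients of $D_j$ by their Taylor polynomials at $X=0$, of degree $m-1$ for $e^i_a$ and of degree $m-2$ for $B$ (so $B$ is dropped if $m=1$). We obtain an operator $\tilde D_j=\gamma_a\tilde e^i_{a,j}\p_i+\tilde B_j$. The coefficients of $D_j-\tilde D_j$, and all their derivatives, are $O(r_j^m)=o(\eps_j)$ on compact sets.

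Let $\zeta_j=z-G_j$, and let $\omega_j$ be the polynomial vector with components $\tilde e^i_{a,j}\p_i\zeta_j$. Then $\omega_j\to dz$, and
$$\tilde D_j(P_j\zeta_j^\kappa)=-\eps_j\,\zeta_j^{\kappa-1}R_j,\qquad R_j:=-\eps_j^{-1}\big(\kappa\gamma(\omega_j)P_j+\zeta_j\tilde D_jP_j\big).$$
The $R_j$ are polynomials of bounded degree, and
$$D_jV_j=\re(\zeta_j^{\kappa-1}R_j)+o(1)$$
smoothly on compact subsets of $\R^n\setminus L$.

We claim that $R_j$ is bounded. Otherwise we divide this equation by $|R_j|\to\infty$. By Step 1 the left side tends to $0$ in the sense of distributions. In the limit we get $\re(z^{\kappa-1}Q)=0$ with $|Q|=1$, which contradicts \eqref{indep}.

By interior elliptic estimates, along a subsequence $R_j\to R$ and $V_j\to V$ smoothly on compact subsets of $\R^n\setminus L$, and $D_0V=\re(z^{\kappa-1}R)$.

To obtain the second condition in \eqref{lin}, multiply $R_j$ by $\gamma(\omega_j)$. Treating $z$ and $\bar z$ as independent variables, substitute $z=G_j(\bar z,y)$, so that $\zeta_j$ becomes $0$. Since $\gamma(\omega_j)^2$ is a scalar, we find
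$$\big(\gamma(\omega_j)R_j\big)\big|_{z=G_j}=s_j\,P_j\big|_{z=G_j},\qquad s_j:=\kappa\,\eps_j^{-1}(\omega_j\cdot\omega_j)\big|_{z=G_j}.$$
The left side converges to $\gamma_+R(0,\bar z,y)$, and $P_j|_{z=G_j}\to c\ne0$. The $s_j$ have bounded degree, so they are bounded, and \eqref{lin} follows in the limit.

\emph{Step 3: conclusion.} Fix $(\xi,\rho)$. By \eqref{Oeps}, a subsequence of $(p_j(\xi,\rho)-p_j)/\eps_j$ converges to some $q_{\xi,\rho}\in\cP_m$. Dividing \eqref{near} by $\eps_j$, we obtain \eqref{camp} with $W_{\xi,\rho}=Tq_{\xi,\rho}$. Proposition \ref{liouville} now gives $V=Tq$ for some $q\in\cP_m$.

For large $j$ the function $\Phi_{p_j+\eps_jq}$ is admissible, and
$$\psi_j-\Phi_{p_j+\eps_jq}=\eps_j\big(V_j-Tq+o(1)\big)=o(\eps_j)$$
uniformly on $\{|X|\le1,\ |z|\ge\frac15\}$. For large $j$ this set contains the region where the error at $(x_j,r_j)$ is measured. Thus $\cE(x_j,r_j)=o(\eps_j)$, a contradiction.
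\end{proof}

\begin{proof}[Proof of Proposition \ref{decay}]
By Lemma \ref{par}, $\cE(x,r)\to0$ as $|x|+r\to0$. Choose $r_0\le1/(2\Lambda)$ such that $\cE\le1$ on the set
$$\mathcal O=\{(x,r):\ x\in\Sigma,\ 0<r\le d(x)\},\qquad d(x):=r_0-|x| .$$
Choose $\theta\le\Lambda^{-2}$ with $\Lambda\theta\le\frac12$ and $(1-\Lambda\theta)^{-\beta}\le\frac32$. For $\tau>0$ define
$$w(x,r)=\Big(\frac r{\theta d(x)}\Big)^\beta+\tau,\qquad\Theta=\sup_{\mathcal O}\frac{\cE}{w}\le\frac1\tau .$$

Suppose that $\Theta>1$. Pick $(x,r)\in\mathcal O$ with $\cE(x,r)>\max\{1,\frac45\Theta\}\,w(x,r)$. Then $w(x,r)<1$, so $r<\theta d(x)$, and $|x|+\Lambda^2r\le\Lambda^{-1}$. Every pair $(x',r')$ in \eqref{hyp} satisfies $d(x')\ge(1-\Lambda\theta)d(x)\ge r'$. It therefore lies in $\mathcal O$, and
$$\cE(x',r')\le\Theta\,w(x',r')\le\tfrac32\,\Theta\,w(x,r)\max\{1,(r'/r)^\beta\}.$$
Lemma \ref{imp} applies with $\eps=\frac32\Theta w(x,r)\ge r^\beta$. It gives $\cE(x,r)\le\frac34\Theta w(x,r)$, contrary to the choice of $(x,r)$.

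Hence $\Theta\le1$ for every $\tau$, and we conclude by letting $\tau\to0$.
\end{proof}

\section{$C^{m,\alpha}$ branch sets}

In this section we prove Theorem \ref{local}. Throughout, $x\in\Sigma$ and $|x|+r$ is small. By Proposition \ref{decay} we can choose an admissible function $\Phi_{x,r}$ with error at most $Cr^\beta$ at $(x,r)$. In the original variables it becomes
$$\Psi_{x,r}(X)=h(x,r)\,\Phi_{x,r}\Big(\frac{X-x}r\Big).$$

\begin{lem}\label{comp}
Fix $\eta>0$. Let $|x|+r$ be small enough, $x'\in\Sigma$, $|x-x'|\le r/4$ and $r/2\le r'\le r$. Then there are an allowed model $\re(cz^\kappa)$ and $p,p'\in\cP_m$ within distance $\eta$ of $(c,0)$ such that
$$\frac{\Psi_{x,r}(x+rX)}{h(x,r)}=\pm\Phi_p(X),\qquad\frac{\Psi_{x',r'}(x+rX)}{h(x,r)}=\pm\Phi_{p'}(X),\qquad|p-p'|\le Cr^\beta .$$
\end{lem}

\begin{proof}
Otherwise the statement fails with $C=j$ along a sequence with $|x_j|+r_j\to0$. We pass to a subsequence and apply Lemma \ref{par} to both approximations. This gives $p_j,p_j'\to(c,0)$. Here $|\xi|\le\frac14$ and $\frac12\le\rho\le1$, so $A(0,1)\cap A(\xi,\rho)$ contains a closed ball. On it both $\Phi_{p_j}$ and $\Phi_{p'_j}$ are within $O(r_j^\beta)$ of $\psi_j$. By \eqref{bilip}, $|p_j-p_j'|=O(r_j^\beta)$, a contradiction.
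\end{proof}

We start with $m=1$.

\begin{lem}\label{unique}
Near $0$ we have $\cN=\kappa$ on $\Sigma$, and \eqref{nondeg} holds. All the limits in Proposition \ref{flat} coincide up to sign.
\end{lem}

\begin{proof}
In setting (A) we have $\Psi_{x,r}=\re(b(\ell+b_0)^\kappa)$, with $b\in\C^k$, $b_0\in\C$ and $\ell$ a complex-valued linear function. Consider the square of its homogeneous part,
$$S_{x,r}(X)=\lim_{t\to\infty}t^{-2\kappa}\,(\Psi_{x,r}\otimes\Psi_{x,r})(tX)=\tfrac12\re\big(b\otimes b\,\ell^{2\kappa}+b\otimes\bar b\,|\ell|^{2\kappa}\big).$$
It is single-valued, and we measure it in the norm of $C(\bar B_1)$. Since $2\kappa\ge1$, the last expression is locally Lipschitz in $(b,\ell)$. Hence, for $(x',r')$ as in Lemma \ref{comp},
\begin{equation}\label{SS}
\|S_{x',r'}-S_{x,r}\|\le Cr^\alpha\|S_{x,r}\|,\qquad C^{-1}\le\frac{r^{2\kappa}\|S_{x,r}\|}{h(x,r)^2}\le C .
\end{equation}

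We take $x'=x$ and sum over dyadic scales. This shows that $S_{x,r}$ converges as $r\to0$ to some $S_x\ne0$, with $\|S_{x,r}-S_x\|\le Cr^\alpha\|S_x\|$. Next we compare $(0,r)$ and $(x,r)$ with $r=4|x|$, and find that $S_x\to S_0$ as $x\to0$. Therefore
$$S_{x,r}\to S_0\quad\text{as }|x|+r\to0 .$$

By \eqref{SS} it follows that $C^{-1}r^\kappa\le h(x,r)\le Cr^\kappa$, and so $\cN(x)=\kappa$.

If $\psi_{x_j,r_j}\to\varphi$, then $r_j^{2\kappa}h(x_j,r_j)^{-2}S_{x_j,r_j}\to\varphi\otimes\varphi$ by Lemma \ref{par}. Thus $\varphi\otimes\varphi$ is a positive multiple of $S_0$, and the normalization of models fixes the multiple. This determines $\varphi$ up to sign.

Finally, let $X\notin\Sigma$ be close to $0$, let $x$ be a nearest point of $\Sigma$, and let $r=2|X-x|$. The point $(X-x)/r$ lies in $B_1$ at distance $\frac12$ from $\Sigma_{x,r}$. By Proposition \ref{flat}, $|\psi(X)|$ is comparable to $h(x,r)$, which gives \eqref{nondeg}.
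\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
By Lemma \ref{unique}, setting (B) is available for every $m\ge2$. In its fixed splitting we have
$$\Psi_{x,r}=\re\big(P_{x,r}(z-G_{x,r})^\kappa\big),\qquad G_{x,r}(X)=z(x)+r\,G\Big(\frac{X-x}r\Big),$$
where $G$ is the second parameter of $\Phi_{x,r}$. Since $\beta+1=m+\alpha$, Lemma \ref{comp} gives
$$|G_{x,r}-G_{x',r'}|\le Cr^{m+\alpha}\quad\text{in }B_r(x).$$
These are polynomials of degree at most $m$. Summing over dyadic scales, we see that $G_{x,r}$ converges as $r\to0$ to a polynomial $G_x$, with $|G_x-G_{x,r}|\le Cr^{m+\alpha}$ in $B_r(x)$. The choice $r=4|x-x'|$ then gives
$$|\p^\mu(G_x-G_{x'})(x)|\le C|x-x'|^{m+\alpha-|\mu|},\qquad|\mu|\le m,$$
for $x,x'\in\Sigma$ near $0$. By Lemma \ref{par} the rescaled polynomial $G$ tends to $0$ as $|x|+r\to0$. Hence $G_x(x)=z(x)$ and $\nabla G_0(0)=0$.

By Whitney's extension theorem \cite[Chapter VI]{St}, there is $\hat G\in C^{m,\alpha}(\R^n;\C)$ whose Taylor polynomial at each $x\in\Sigma$ near $0$ is $G_x$. Thus, near $0$, the set $\Sigma$ is contained in $\Gamma=\{z=\hat G\}$. This is a $C^{m,\alpha}$ submanifold of codimension two, tangent to $L$ at $0$.

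We claim that $\Sigma=\Gamma$ near $0$. Otherwise there are points $X_j\in\Gamma\setminus\Sigma$ with $X_j\to0$. Let $x_j\in\Sigma$ be a nearest point to $X_j$, and let $r_j=|X_j-x_j|$. Since $\Gamma$ is $C^1$, a subsequence of $(X_j-x_j)/r_j$ converges to a point of $L$. But these points are at distance $1$ from $\Sigma_{x_j,r_j}$, which contradicts Proposition \ref{flat}(a).

We have shown that $\Sigma$ is $C^{m,\alpha}$ in a neighborhood of $0$ which may depend on $m$. By Lemma \ref{unique}, there is a fixed neighborhood of $0$ in which every point of $\Sigma$ is a continuity point of $\cN|_\Sigma$. We apply the result at each of these points and for each $m$, and conclude that $\Sigma$ is $C^\infty$ there.
\end{proof}

\section{Proofs of the auxiliary results}

We begin with the Liouville theorem.

\begin{proof}[Proof of Proposition \ref{liouville}]
Let $\cT=\bigcup_m\cT_m$. This is the space of all functions $\re(z^\kappa P+c\,z^{\kappa-1}G)$ with $P$ and $G$ polynomials and $G$ scalar. In this proof constants may depend on $V$.

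\emph{Step 1: growth, and behavior near $L$.} Given $\xi\in L$, write each $W\in\cT_m$ as $\sum_{d=-1}^{m-1}W^d$, where $W^d$ is homogeneous of degree $\kappa+d$ about $\xi$. Let $|W^d|$ be the size of its coefficients. Note that $W^{-1}=\re(\eta\,c\,z^{\kappa-1})$ with $\eta\in\C$.

Let $A'(\xi,\rho)=A(\xi,\rho)\cap B_{\rho/2}(\xi)$. By scaling and \eqref{indep}, the suprema of $|W|$ over $A(\xi,\rho)$ and over $A'(\xi,\rho)$ are both comparable to $\sum_d\rho^{\kappa+d}|W^d|$. If $\rho/2\le\rho'\le\rho$, then $A'(\xi,\rho)\subset A(\xi,\rho')$, and \eqref{camp} gives
\begin{equation}\label{dyad}
|W^d_{\xi,\rho}-W^d_{\xi,\rho'}|\le C\rho^{-d}\max\{1,\rho^\beta\}.
\end{equation}
Since $d<\beta$, summing at $\xi=0$ yields
\begin{equation}\label{growth}
|V|\le C\rho^{\kappa+\beta}\quad\text{in }A(0,\rho),\qquad\rho\ge1 .
\end{equation}

For general $\xi$ and $\rho=2(1+|\xi|)$ we have $A'(\xi,\rho)\subset A(0,\rho)$, and so $|W^d_{\xi,\rho}|\le C\rho^{\beta-d}$. We sum \eqref{dyad} starting from this scale. For $\rho\le1$ we find that the coefficient $\eta$ of $W^{-1}_{\xi,\rho}$ is within $C\rho$ of a limit $\eta(\xi)$, and that
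$$|\eta(\xi)|\le C(1+|\xi|)^{\beta+1},\qquad\rho^d|W^d_{\xi,\rho}|\le C\big((1+|\xi|)^{\beta+1}+|\log\rho|\big)\quad(d\ge0).$$
For $\rho\ge1$ the coefficients grow at most polynomially in $\rho$ and $|\xi|$. A point $(z,y)$ belongs to $A(\xi,2|z|)$ with $\xi=(0,y)$. Hence there is an exponent $q$ such that
\begin{equation}\label{edge}
\begin{aligned}
|V-\re(\eta(y)\,c\,z^{\kappa-1})|&\le C(1+|y|)^q|z|^{\kappa-\frac12}&&\text{if }|z|\le\tfrac12,\\
|V|&\le C(1+|X|)^q&&\text{if }|z|\ge\tfrac12 .
\end{aligned}
\end{equation}

\emph{Step 2: reduction to a harmonic function.} Applying $D_0$ to \eqref{lin}, we get
$$\Delta V=-\re\big((\kappa-1)z^{\kappa-2}\gamma_+R+z^{\kappa-1}D_0R\big).$$
This is a finite sum of terms $\re(b\,z^i\bar z^jy^\mu)$ with $i\in\kappa-2+\N$ and $j\in\N$. By the second condition in \eqref{lin}, $b\in\C c$ whenever $i=\kappa-2$. We have
$$\Delta(z^{i+1}\bar z^{j+1}y^\mu)=4(i+1)(j+1)z^i\bar z^jy^\mu+z^{i+1}\bar z^{j+1}\Delta_yy^\mu,$$
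and $i+1\ne0$. By induction on $|\mu|$ there is $V_0\in\cT$ with $\Delta V_0=\Delta V$, all of whose terms vanish to order at least $\kappa$ on $L$. Thus $U=V-V_0$ is harmonic, and it satisfies \eqref{edge} with a larger $q$.

\emph{Step 3: Fourier modes.} Write $z=te^{i\theta}$ and
$$U=\sum_{\nu\in\frac12+\N}\re\big(U_\nu(t,y)e^{i\nu\theta}\big).$$
The function $F_\nu=t^{-\nu}U_\nu$ solves
$$\p_t^2F_\nu+\frac{2\nu+1}t\,\p_tF_\nu+\Delta_yF_\nu=0 .$$
We may therefore view it as a harmonic function on $(\R^{2\nu+2}\setminus\{0\})\times\R^{n-2}$, radial in the first factor. By \eqref{edge} it is locally $O(t^{\kappa-1-\nu})$. This is $o(t^{-2\nu})$, and so the singularity at $t=0$ is removable, unless $\kappa=\nu=\frac12$. We leave that case to Step 4.

In all other cases $F_\nu$ is an entire harmonic function, whose averages over balls grow polynomially. Hence it is a polynomial in $(t^2,y)$. It vanishes when $\nu>q$, because then it tends to $0$ as $t\to\infty$. The corresponding term of $U$ is $\re(z^\nu F_\nu(z\bar z,y))$, and there are three possibilities.
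\begin{itemize}
\item If $\nu\ge\kappa$, this term belongs to $\cT$.
\item If $\nu=\kappa-1$, then $F_\nu(0,y)=\eta(y)c$ by \eqref{edge}, so again it belongs to $\cT$.
\item If $\nu<\kappa-1$, then $F_\nu(0,y)=0$ by \eqref{edge}. The equation determines the coefficients of the powers of $t^2$ recursively, so $F_\nu=0$.
\end{itemize}

\emph{Step 4: the mode $\nu=\kappa=\frac12$.} The function $f=t^{1/2}U_{1/2}$ is harmonic in the half-space $\{(t,y):t>0\}$ and has polynomial growth. By \eqref{edge},
$$f(t,y)\to\overline{\eta(y)}\,\bar c\quad\text{locally uniformly as }t\to0 .$$
Write $f=u\,\bar c+f^\perp$, with $u$ scalar and $f^\perp$ orthogonal to $\bar c$ for the Hermitian product. By odd reflection, $f^\perp$ is a polynomial which is odd in $t$.

To determine $u$ we return to the first order equation. Since $\gamma_+c=0$, we have $D_0U=\re(z^{-1/2}R')$ for some polynomial $R'$. The coefficient of $e^{-i\theta/2}$ in $2D_0U$ is
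$$\tfrac12\gamma_+\Big(\p_t+\frac1{2t}\Big)U_{1/2}+\tfrac12\gamma_-\Big(\p_t+\frac3{2t}\Big)\overline{U_{3/2}}+\gamma(dy_l)\,\p_{y_l}\overline{U_{1/2}} .$$
After multiplication by $t^{1/2}$, this must be a polynomial in $(t,y)$. The contributions of $U_{3/2}$ and $f^\perp$ are already known to be polynomials. Hence
\begin{equation}\label{neu}
\tfrac12(\p_tu)\,\gamma_+\bar c+(\p_{y_l}\bar u)\,\gamma(dy_l)c\quad\text{is a polynomial.}
\end{equation}

We take the bilinear product of \eqref{neu} with $\gamma_-c$. The matrices $\gamma(dy_l)$ and $\gamma_-$ are skew and anticommute, so their product is skew, and
$$\gamma(dy_l)c\cdot\gamma_-c=-c\cdot\gamma(dy_l)\gamma_-c=0 .$$
On the other hand $\gamma_+\bar c\cdot\gamma_-c=|\gamma_-c|^2\ne0$. Thus $\p_tu$ is a polynomial, and $u$ is the sum of a polynomial and a function $u_0(y)$. Since $u$ is harmonic, $\Delta u_0$ is a polynomial. As $u_0$ has polynomial growth, it is a polynomial too.

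We conclude that $f=f_0(t^2,y)\,\bar c+t f_1(t^2,y)$, with $f_0$ a scalar polynomial and $f_1$ a vector polynomial. Therefore
$$\re(U_{1/2}e^{i\theta/2})=\re\big(c\,z^{-1/2}\bar f_0(z\bar z,y)+z^{1/2}f_1(z\bar z,y)\big)\in\cT .$$

In all cases we have shown that $V\in\cT$. Since $\beta<m$, the bound \eqref{growth} excludes homogeneous components of degree $\kappa+m$ or higher. Hence $V\in\cT_m$.
\end{proof}

We turn to the monotonicity of the frequency. For $n\le4$ it is proved in \cite{T}. We include the argument, which follows \cite{Z}, because we need it in every dimension. In the next lemma balls are geodesic. Let $\mathcal R=D^2-\nabla^*\nabla$ be the Weitzenb\"ock endomorphism, and set
$$H=r^{1-n}\int_{\p B_r(x)}|\psi|^2,\qquad J=r^{2-n}\int_{B_r(x)}|\nabla\psi|^2,$$
$$I=J+r^{2-n}\int_{B_r(x)}\langle\mathcal R\psi,\psi\rangle,\qquad N(x,r)=\frac IH .$$

\begin{lem}\label{mono}
For $x$ in a compact set and $r$ small, we have $H>0$, $H+J\le2(1+N)H$, and, for almost every $r$,
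\begin{equation}\label{freq}
(\log H)'=\frac{2N}r+O(r),\qquad N'\ge\frac{2}{r^nH}\int_{\p B_r(x)}|r\nabla_r\psi-N\psi|^2-Cr(1+N).
\end{equation}
\end{lem}

\begin{proof}
Let $\chi$ be smooth, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. The sections $\psi^t=\chi(|\psi|/t)\psi$ are smooth and vanish near $Z$. Moreover $|\nabla\psi^t-\nabla\psi|\le C|\nabla\psi|\,\mathbf 1_{\{0<|\psi|<2t\}}$. Therefore, as $t\to0$,
\begin{equation}\label{trunc}
\psi^t\to\psi\ \text{ in }W^{1,2}_{loc},\qquad D\psi^t\to0\ \text{ in }L^2_{loc}.
\end{equation}
For a compactly supported section $\phi$, the Weitzenb\"ock formula gives
$$\int\langle\nabla\psi^t,\nabla\phi\rangle+\langle\mathcal R\psi^t,\phi\rangle=\int\langle D\psi^t,D\phi\rangle .$$

First take $\phi$ to be $\psi^t$ times a radial cutoff, and let $t\to0$. This gives $I=r^{2-n}\int_{\p B_r}\langle\psi,\nabla_r\psi\rangle$ for almost every $r$. Hence $H'=2I/r+O(rH)$.

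Next take $\phi=\nabla_Y\psi^t$, where $Y$ is a compactly supported vector field, and commute the derivatives. The right side becomes
$$-\tfrac12\int|D\psi^t|^2\operatorname{div}Y+O\Big(\int_{\operatorname{supp}Y}|D\psi^t|\,(|\nabla\psi^t|+|\psi^t|)\Big),$$
which tends to $0$ by \eqref{trunc}. The same commutation on the left side then yields
$$\Big|\int|\nabla\psi|^2\operatorname{div}Y-2\langle\nabla_{e_a}\psi,\nabla_{\nabla_{e_a}Y}\psi\rangle\Big|\le C\int|Y||\psi||\nabla\psi| .$$
We choose $Y$ to be $r\p_r$ times a radial cutoff. We also use the Poincar\'e inequality $r^{-n}\int_{B_r}|\psi|^2\le C(H+J)$ for the function $|\psi|\in W^{1,2}_{loc}$. The result is
$$I'=2r^{2-n}\int_{\p B_r}|\nabla_r\psi|^2+O(r(H+J)),\qquad I=J+O(r^2(H+J)).$$
In particular $H+J\le2(H+I)$ for small $r$, and \eqref{freq} follows wherever $H>0$.

Suppose that $H(x,r_1)>0$ for one small radius $r_1$. By \eqref{freq}, $N$ stays bounded above as $r$ decreases from $r_1$, so $H$ cannot vanish at a smaller radius. Since $N\ge-\frac12$, it cannot vanish at a larger one either. Thus, if $H(x,\cdot)$ has a zero, then $\psi$ vanishes on a ball around $x$ of locally uniform radius. The same then holds at every point of that ball. As $M$ is connected we would get $Z=M$, which is excluded.
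\end{proof}

\begin{proof}[Proof of Lemma \ref{basic}]
By \eqref{freq} the function $e^{Cr^2}(1+N(x,r))$ is nondecreasing in $r$, and it is continuous in $x$. So $\cN(x)=\lim_{r\to0}N(x,r)$ exists and is upper semicontinuous. The first formula in \eqref{freq} shows that $\cN(x)$ is the order of vanishing. It is positive on $\Sigma$ by Definition \ref{def}(iii).

Near a point of $Z\setminus\Sigma$ we can trivialize $\cI$. By \eqref{trunc}, the extension of $\psi$ by zero is then a weak solution, hence a smooth one. It does not vanish on any open set, because $H>0$. By unique continuation \cite{A}, two such local solutions on a ball differ by a constant sign. These signs define the extension of $\cI$.
\end{proof}

To exclude integer frequencies we need a topological lemma. It says that a branch point must show its monodromy at some point and scale nearby.

\begin{lem}\label{loops}
Let $\delta=10^{-4}$ and $r_1>0$. Suppose that for every $x\in\Sigma\cap B_{r_1}$ and $r\le r_1$ there is an $(n-2)$-plane $L_{x,r}$ through $x$ with the following property: $\Sigma\cap B_r(x)$ lies in the closed $\delta r$-neighborhood of $L_{x,r}$, and $\cI$ is trivial on the part of $B_r(x)$ outside this neighborhood. Then $0\notin\Sigma$.
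\end{lem}

\begin{proof}
Assume that $0\in\Sigma$, and let $d=\dist(\cdot,\Sigma)$. For $x,r$ as above we have $d\ge\dist(\cdot,L_{x,r})-\delta r$ in $B_{r/2}(x)$. To \emph{push} a point means to move it away from $L_{x,r}$ along a normal ray. We use two facts.
\begin{itemize}
\item[(a)] A loop in $B_{r/2}(x)$ on which $d>3\delta r$ has trivial monodromy. Indeed, we can perturb it to miss $L_{x,r}$ and then push it out of the $2\delta r$-neighborhood of $L_{x,r}$ without meeting $\Sigma$.
\item[(b)] If $X\in B_{r/4}(x)$ is pushed by a length $\tau\le r/4$, then at the new point
$$d\ge\max\{d(X)-\tau,\ \tau-\delta r\}\ge\tfrac12(d(X)-\delta r).$$
\end{itemize}

We claim that a loop near $0$ on which $d\ge t$ can be replaced by a loop with the same monodromy on which $d\ge2t$, lying within distance $111t$ of the first.

Let $r=200t$, so that $\delta r=t/50$. Divide the loop by points $X_i$ into arcs of diameter at most $t$. If $d(X_i)\ge10t$, set $Y_i=X_i$. Otherwise push $X_i$ by $11t$, using the plane at a nearest point of $\Sigma$, and call the result $Y_i$. By (b), $d(Y_i)\ge10t$, and $d>t/3$ along the way.

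If neither $X_i$ nor $X_{i+1}$ has moved, we keep the arc between them, on which $d\ge9t$. Otherwise there is $x\in\Sigma$ with $X_i,X_{i+1}\in B_{11t}(x)$, and then $Y_i,Y_{i+1}\in B_{22t}(x)$. We push $Y_i$ and $Y_{i+1}$ by $25t$ away from $L_{x,r}$, and join the two endpoints inside the connected set $B_{100t}(x)\cap\{\dist(\cdot,L_{x,r})\ge25t\}$. By (b), this is a path from $Y_i$ to $Y_{i+1}$ on which $d\ge4t$. The closed curve through $X_i,X_{i+1},Y_{i+1},Y_i$ lies in $B_{r/2}(x)$, and on it $d>t/3>3\delta r$. By (a) its monodromy is trivial. This proves the claim.

Let $\rho=r_1/500$, and take any loop in $B_\rho\setminus\Sigma$. We apply the claim repeatedly, doubling $t$ as long as $t<\rho$. We end with a loop in $B_{223\rho}$ on which $d\ge\rho$. By (a) with $x=0$ and $r=446\rho$, its monodromy is trivial. Thus $\cI$ is trivial on $B_\rho\setminus\Sigma$, which contradicts $0\in\Sigma$.
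\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}]
For $x\in\Sigma$ and $r\le r_1$, with $r_1$ small, we have
$$1+\cN(x)\le e^{Cr^2}(1+N(x,r))\le e^{Cr_1^2}(1+N(x,r_1)).$$
Both $\cN|_\Sigma$ and $N(\cdot,r_1)$ are continuous at $0$. Letting $|x|+r\to0$ and then $r_1\to0$, we obtain
\begin{equation}\label{pinch}
N(x,r)\to\kappa\qquad\text{as }|x|+r\to0,\quad x\in\Sigma .
\end{equation}

By \eqref{pinch} and Lemma \ref{mono}, $H(x_j,r_j)$ is comparable to $h(x_j,r_j)^2$, and $|\psi_j|$ and $|\nabla\psi_j|$ are bounded in $L^2_{loc}(\R^n)$. The single-valued functions $\psi_j\otimes\psi_j$ are therefore bounded in $W^{1,1}_{loc}$. Along a subsequence they converge in $L^1_{loc}$ to a function $S$ with $\int_{B_1}\operatorname{tr}S=|B_1|$. It follows that $|\psi_j|\to(\operatorname{tr}S)^{1/2}$ in $L^2_{loc}$. We may also assume that $\Sigma_{x_j,r_j}$ converges locally in Hausdorff distance to a closed set $\Sigma_\infty\ni0$. Let $L$ be the linear span of $\Sigma_\infty$.

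Let $\xi\in\Sigma_\infty$, and choose $\xi_j\in\Sigma_{x_j,r_j}$ with $\xi_j\to\xi$. We integrate the second formula in \eqref{freq}, centered at $x_j+r_j\xi_j$, between two radii comparable to $r_j$. The rescaled metrics and connections converge to the flat ones, so \eqref{pinch} gives
$$(X-\xi)\cdot\nabla\psi_j-\kappa\psi_j\to0\quad\text{in }L^2_{loc}(\R^n\setminus\{\xi\}).$$
Hence $S$ is homogeneous of degree $2\kappa$ about every point of $\Sigma_\infty$. Consequently it is invariant under translations along $L$.

On a closed ball which does not meet $L$, the $\psi_j$ are smooth single-valued solutions for large $j$. By interior estimates a subsequence converges smoothly to some $\varphi$ with $D_0\varphi=0$ and $\varphi\otimes\varphi=S$. If $\dim L=n$, then $S$ is constant. If $\dim L=n-1$, then $\varphi$ depends on one variable, and $D_0\varphi=0$ makes it locally constant. Both cases are impossible, since $S\ne0$ is homogeneous of degree $2\kappa>0$. Thus $\dim L\le n-2$.

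The complement of $L$ is simply connected if $\dim L\le n-3$, and its fundamental group is $\Z$ if $\dim L=n-2$. After passing to a further subsequence, we are in one of two cases.

\emph{Case 1: on each compact subset of $\R^n\setminus L$ the rescaled line bundles are trivial for large $j$.} Then $\varphi$ is single-valued and harmonic outside $L$, with $\varphi,\nabla\varphi\in L^2_{loc}(\R^n)$. Since $L$ has zero capacity, $\varphi$ is a homogeneous harmonic polynomial, and $\kappa$ is an integer.

\emph{Case 2: $\dim L=n-2$, and they are isomorphic to the M\"obius bundle.} Then $\varphi$ is a homogeneous harmonic section which depends only on $z$. Hence $\kappa\in\frac12+\N$ and $\varphi=\re(cz^\kappa)$, and $D_0\varphi=0$ means that $\gamma_+c=0$. Moreover $\Sigma_\infty=L$. Indeed, if a ball centered on $L$ missed $\Sigma_{x_j,r_j}$ for large $j$, then the circles around $L$ in that ball would have trivial monodromy. So (a) and (b) hold.

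Suppose that $\kappa\notin\frac12+\N$. Then every sequence $(x_j,r_j)$ has a subsequence as in Case 1. We enlarge $L$ to an $(n-2)$-plane if necessary, and conclude by contradiction that the hypothesis of Lemma \ref{loops} holds for some $r_1>0$. This is impossible, because $0\in\Sigma$. Hence $\kappa\in\frac12+\N$, and only Case 2 occurs.
\end{proof}

\end{document}
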